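\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{asu}{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title{Global smooth solutions of arbitrary amplitude for the subsonic wave of compressible Euler equations with spherical symmetry: a sharp superharmonic criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that a spherically symmetric isentropic gas in $\R^3$, initially at rest with density $\rho_0$, stays smooth for all positive and negative time if $\rho_0^{\gamma+1}$ is superharmonic and $\frac75\le\gamma\le3$. No smallness is assumed, and the statement fails for every exponent below $\gamma+1$. For $1<\gamma<\frac75$ we need an additional bound on the logarithmic slope of $\rho_0$, which still allows any amplitude. The proof rests on an invariant domain for subsonic expanding waves which involves one second derivative and is valid up to the center of symmetry. As a limit case, we obtain implosions with a prescribed density profile which are continued after the collapse without any shock.
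\end{abstract}

2020 \textit{Mathematics Subject Classification:} 76N15, 35Q31, 35L65, 35L67.

\section{Introduction}

This paper concerns large smooth solutions of the three-dimensional isentropic Euler equations with spherical symmetry,
\begin{equation}\label{Euler}
(r^2\rho)_t+(r^2\rho u)_r=0,\qquad
(r^2\rho u)_t+(r^2\rho u^2)_r+r^2p_r=0,\qquad p=K\rho^\gamma .
\end{equation}
Here $r=|x|$, $\rho$ is the density, $u$ is the radial velocity, $K>0$ and $1<\gamma\le3$. We call data or solutions \emph{smooth} if $\rho>0$ and if $\rho$ and $ux/|x|$ are $C^\infty$ in Cartesian coordinates, the center included.

In one space dimension the smooth theory is complete. By Lax \cite{Lax} and Chen, Pan and Zhu \cite{CPZ}, a solution stays smooth exactly when its data contain no compression. In particular, a gas at rest with nonconstant density always breaks down. In three dimensions, breakdown was proved by Sideris \cite{Sid1} under integral conditions, and shock formation was described by Christodoulou and Miao \cite{CM}. Recently Klainerman, Wang, Yang and Yu \cite{KWYY} showed that shocks form from all nontrivial, small, compactly supported irrotational perturbations of a constant state. The density can also blow up at the center \cite{MRRS,BCG,CSV}.

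Most known global smooth solutions rely on a strong expansion of the gas. This is the case for the small density solutions of Serre \cite{Serre} and Grassin \cite{Grassin}, and for the affine motions of Sideris \cite{Sid2} and their small perturbations \cite{HJ,SS}. For large radial data, Chen, El-Katri, Hu and Shen \cite{CEHS}, continuing \cite{CCW}, introduced rarefaction/compression (R/C) characters $\alpha,\beta$ which vanish on stationary flows. They proved global existence when $\alpha,\beta\ge0$ and the Mach number is at least $\frac2{\gamma-1}$. See \cite{CEH} for non-isentropic flow. The Mach number condition fails near a center with positive density, so in \cite{CEHS} the center is either a vacuum point or is surrounded by an exactly affine motion. In the subsonic regime the signs $\alpha,\beta\ge0$ are not preserved in general, even away from the center \cite{ACEL}.

Near a constant state with positive density, Yu \cite{Yu} constructed nontrivial future-global solutions. The work closest to ours is that of Abbrescia, Speck and Yu \cite{ASY}. For a general pressure law, they proved existence on the entire spacetime for open sets of \emph{small} radial data whose density has a $1/r$ tail of the appropriate sign. The tail makes the outgoing radiation rarefactive.

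The purpose of this paper is to give a criterion for global smoothness which, like the one of Lax, is a sign condition with no restriction on the amplitude, and which allows waves to focus at a center with positive density. For a gas at rest it reads
\begin{equation}\label{super}
u_0=0,\qquad \Delta\big(\rho_0^{\gamma+1}\big)\le0\quad\hbox{in }\R^3 .
\end{equation}
For example, $\rho_0^{\gamma+1}=\bar\rho^{\,\gamma+1}+\lambda(1+r^2)^{-1/2}$ is allowed for all $\bar\rho\ge0$ and all $\lambda>0$. Nonconstant positive superharmonic functions do not exist in dimensions one and two, and in $\R^3$ they approach their limit no faster than $1/r$. So \eqref{super} does not conflict with the breakdown results above.

The idea comes from linear acoustics with unit sound speed. There the divergence $\theta$ of the velocity satisfies $(\partial_t-\partial_r)(\partial_t+\partial_r)(r\theta)=0$. The inequality $(\partial_t+\partial_r)(r\theta)\ge0$ is carried inward, and it carries the inequality $r\theta\ge0$ outward from the center. This is the classical positivity property of the wave equation in $\R^3$, used for instance by Keller \cite{Keller}. We find nonlinear versions of these two inequalities which are preserved by \eqref{Euler}. Let $h=\sqrt{K\gamma}\,\rho^{(\gamma-1)/2}$ be the sound speed, and put
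\[
c_1=u-h,\qquad c_2=u+h,\qquad \partial_i=\partial_t+c_i\partial_r,\qquad D_i=\frac rh\,\partial_i ,
\]
\[
k=\frac{\gamma+1}4,\qquad \delta=\frac1{4k},\qquad
M=\frac uh,\qquad \xi=-D_2\ln\rho,\qquad \eta=-D_1\ln\rho .
\]
The two new variables are
\begin{equation}\label{ThP}
\Theta=(1+M)^2\eta+(1-M)^2\xi-4M^3,\qquad P=D_2\xi-\sigma(M,\xi),
\end{equation}
where
\begin{equation}\label{sigma}
\sigma=-\xi+(4k+2)\xi^2-9M\xi+6M^2+(4k-4)M\xi^2+(8k+4)M^2\xi^2-6M^3\xi .
\end{equation}
At $t=0$ all these quantities are determined by the data; see Sections \ref{S2} and \ref{S3}. We consider subsonic expanding waves with the following two properties.

\begin{asu}\label{asu1}
The data $(\rho_0,u_0)$ are smooth, $\rho_0$ is bounded, and at $t=0$
\begin{equation}\label{signs}
0\le M\le\xi,\qquad \Theta\ge0,\qquad P\ge0 .
\end{equation}
\end{asu}

\begin{asu}\label{asu2}
One of the following holds at $t=0$:
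\begin{itemize}
\item[{\rm(a)}] $\frac75\le\gamma\le3$, $\ M<\frac34\delta$ and $\xi\le\bar\xi(M):=\delta(1+2M)-M^2$;
\item[{\rm(b)}] $1<\gamma\le3$ and $\xi\le\ve_*$, where $\ve_*>0$ is the absolute constant fixed in Section \ref{S4}.
\end{itemize}
\end{asu}

For $\frac75\le\gamma\le3$, condition \eqref{super} implies both assumptions. Our results are as follows.
\begin{itemize}
\item[1.] Under Assumptions \ref{asu1} and \ref{asu2}, the solution is smooth on $\R^3\times[0,\infty)$: Theorem \ref{ex1}.
\item[2.] If $\frac75\le\gamma\le3$ and \eqref{super} holds, the solution is smooth on $\R^3\times\R$, and converges uniformly to a constant state as $t\to\pm\infty$. The same is true for $1<\gamma<\frac75$ if also $r|\rho_0'|\le\ve_*\rho_0$: Theorem \ref{ex2}.
\item[3.] If such a density is allowed to be infinite at $r=0$, it is the collapse profile of an implosion which is locally Lipschitz away from a single point of spacetime: Theorem \ref{ex3}.
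\item[4.] If $\gamma+1$ is replaced in \eqref{super} by any smaller positive exponent, there are data arbitrarily close to a constant which break down in finite time: Theorem \ref{sing}.
\end{itemize}

The range $\frac75\le\gamma\le3$ contains the diatomic and monatomic gases. By Theorem \ref{ex2}, a gas can start uniformly as close as we wish to a constant state with positive density, compress itself by any prescribed factor, and return to that state without losing smoothness. We know of no earlier result giving bounded, vacuum-free, smooth solutions of \eqref{Euler} with large amplitude on the entire spacetime. Implosions without a reflected shock were found by Jenssen \cite{Jenssen} among self-similar flows; Theorem \ref{ex3} needs no self-similarity.

We use several ideas from earlier work. The variable $\Theta$ is a weighted sum of the characters of \cite{CEHS}, and so it vanishes on stationary flows. Invariant domains for gradient variables were used in \cite{Chen,CCW,CEHS}, and commuting the characteristic derivatives is the method of characteristic decomposition \cite{LZZ}. The stabilizing role of a slowly decaying tail was identified in \cite{Yu,ASY}.

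Section \ref{S2} relates our variables to the R/C characters, and Section \ref{S3} derives their equations. Section \ref{S4} contains the invariant domain and the density bounds. The existence theorems are proved in Section \ref{S5}, and the optimality of the exponent in Section \ref{S6}.

\section{The gradient variables}\label{S2}

We write
\[
\kappa=\frac{\gamma-1}2=2k-1,\qquad \tau=3k-2 .
\]
Note that $\frac12<k\le1$, and that $\gamma\ge\frac75$ means $k\ge\frac35$. For smooth solutions, \eqref{Euler} is equivalent to
\[
\partial_2u+h\,\partial_2\ln\rho=-\frac{2uh}r,\qquad
\partial_1u-h\,\partial_1\ln\rho=\frac{2uh}r .
\]
Therefore
\begin{equation}\label{basic}
\begin{aligned}
D_2u&=h(\xi-2M),& D_2\ln h&=-\kappa\xi,& D_2\ln r&=M+1,\\
D_1u&=h(2M-\eta),& D_1\ln h&=-\kappa\eta,& D_1\ln r&=M-1,
\end{aligned}
\end{equation}
and
\begin{equation}\label{Meq}
D_2M=(1+\kappa M)\xi-2M,\qquad D_1M=2M-(1-\kappa M)\eta .
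\end{equation}
Since $D_2-D_1=2r\partial_r$, we also have
\begin{equation}\label{space}
\frac{\xi+\eta}2=\frac rh\Big(u_r+\frac{2u}r\Big),\qquad
\frac{\eta-\xi}2=\frac{r\rho_r}\rho .
\end{equation}
In particular $M/r$, $\xi/r$, $\eta/r$, $\Theta/r$ and $P/r$ are smooth functions of $(r,t)$ up to $r=0$.

The R/C characters of \cite{CEHS} are
\[
\alpha=\frac hr\Big(\eta-\frac{2M^2}{1+M}\Big),\qquad
\beta=\frac hr\Big(\xi+\frac{2M^2}{1-M}\Big),
\]
and
\[
\frac{h^3}r\,\Theta=c_2^2\alpha+c_1^2\beta=-2\,\partial_t\Big(\frac{u^2}2+\frac{h^2}{\gamma-1}\Big).
\]
Thus $\Theta\ge0$ says that the velocity potential is convex in time. It allows compression in the outgoing wave, as long as the incoming wave is rarefactive enough. We will also use the identities
\begin{equation}\label{eta0}
\eta=\underline\eta+\frac{\Theta}{(1+M)^2},\qquad
\underline\eta(M,\xi):=\frac{4M^3-(1-M)^2\xi}{(1+M)^2},
\end{equation}
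\begin{equation}\label{div}
(1+M)^2(\xi+\eta)=\Theta+4M\xi+4M^3 .
\end{equation}

\section{Riccati equations}\label{S3}

Denote
\[
J=1-M-\tau\xi,\qquad N=-k\xi^2+4M\xi-6M^2 .
\]

\begin{lemma}\label{ric1}
For a smooth solution and $r>0$, we have $[D_1,D_2]=\omega_1D_1+\omega_2D_2$, where
\[
\omega_1=-1-3M+(1-k)\xi+k\eta,\qquad \omega_2=-1+3M-k\xi-(1-k)\eta .
\]
Moreover
\begin{align}
D_1\xi&=N-J\eta,\label{xieq}\\
D_2\eta&=(1+M)\xi-6M^2+(\tau\xi+4M)\eta-k\eta^2 .\label{etaeq}
\end{align}
\end{lemma}

\begin{proof}
The commutator is a combination of $D_1$ and $D_2$. Applying it to $t$ and to $\ln r$, we get from \eqref{basic} and \eqref{Meq}
\[
\omega_1+\omega_2=-2+\kappa(\eta-\xi),\qquad \omega_2-\omega_1=6M-\xi-\eta,
\]
which gives the coefficients. Applying it to $\ln\rho$ and to $u$, we get
\begin{align*}
D_1\xi-D_2\eta&=\omega_2\xi+\omega_1\eta,\\
D_1\xi+D_2\eta&=\omega_2\xi-\omega_1\eta+2\big(\xi-\eta+\kappa\xi\eta+M(\xi+\eta)-6M^2\big).
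\end{align*}
The sum and the difference are \eqref{xieq} and \eqref{etaeq}.
\end{proof}

It follows that $P=2r\xi_r+N-J\eta-\sigma$ involves only spatial derivatives. If $u_0=0$, then at $t=0$
\begin{equation}\label{rest}
M=\Theta=0,\qquad \xi=-\eta=-\frac{r\rho_0'}{\rho_0},\qquad
P=2(r\xi_r+\xi-4k\xi^2)=-2\delta r^2\,\frac{\Delta(\rho_0^{\gamma+1})}{\rho_0^{\gamma+1}} .
\end{equation}

The next lemma is the basis of the paper. It is stated for $\Theta$ and for
\[
G=\frac{\rho^{\gamma-2}P}{r},\qquad W=\bar\xi(M)-\xi .
\]

\begin{lemma}\label{ric2}
For a smooth solution with $|M|<1$ and $r>0$,
\begin{align}
D_1G&=(6M-3k\xi)G+\frac{\rho^{\gamma-2}}r\big(A(\xi+\eta)+B\big),\label{Geq}\\
D_2\Theta&=(1-M)^2P+\mu\Theta-\frac{k\Theta^2}{(1+M)^2}+Q,\label{Theq}\\
D_1(h^2W)&=h^2E,\label{Weq}\\
D_2(\xi-M)&=P+(\tilde\mu-2)(\xi-M)+M^2\big(2k-4(1-k)M+(8k-2)M^2\big).\label{beq}
\end{align}
Here $\mu$ and $\tilde\mu$ are smooth functions of $(M,\xi)$ which vanish at $(0,0)$, and
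\begin{align*}
A&=A_2\xi^2+A_1\xi-2\tau M^2-6M^3(1-M),\\
B&=M\big(-B_3\xi^3+B_2\xi^2+B_1\xi-36M^4\big),\\
Q&=M^3(1+M)^{-2}\big(Q_2\xi^2+Q_1\xi+Q_0\big),\\
E&=(k\xi+2\delta M)(\xi+\eta)+M\big(4W-2\delta\xi+(2-8\delta)M+4M^2\big),
\end{align*}
with
\begin{align*}
A_2&=-3k(1+k)+8k(5-2k)M-12(4k^2-1)M^2,\\
A_1&=2k+(20k-16)M+(8k-2)M^2+(14k-20)M^3,\\
B_3&=12k(3-k)-(8k+4)(5k-3)M,\\
B_2&=24-8k-(52k+14)M+(16-10k)M^2,\\
B_1&=48kM^2+(96k+24)M^3,\\
Q_2&=4(1-M)\big(1-M^2+k(1-3M-2M^2)\big),\\
Q_1&=10-4M^2-6M^4-4k(1+6M-3M^2),\\
Q_0&=16M^2\big(1+(1-k)M\big).
\end{align*}
\end{lemma}

\begin{proof}
By Lemma \ref{ric1},
\[
D_1D_2\xi=D_2(N-J\eta)+\omega_1(N-J\eta)+\omega_2D_2\xi .
\]
When we insert \eqref{etaeq}, the terms in $\eta^2$ cancel, and
\[
D_1D_2\xi=\big(-1+7M-3k\xi+(4k-3)\eta\big)D_2\xi+U_1\eta+U_0,
\]
where
\begin{align*}
U_1&=D_2M+kN+J(1-M-\kappa\xi),\\
U_0&=(4\xi-12M)D_2M-J\big((1+M)\xi-6M^2\big)-\big(1+3M-(1-k)\xi\big)N .
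\end{align*}
Now substitute $D_2\xi=P+\sigma$, and compute $D_1\sigma$ from \eqref{Meq} and \eqref{xieq}. The terms without $P$ are affine in $\eta$. Hence
\begin{equation}\label{Peq}
D_1P=\big(-1+7M-3k\xi+(4k-3)\eta\big)P+A(\xi+\eta)+B,
\end{equation}
with
\begin{align*}
A&=U_1+(4k-3)\sigma+J\sigma_\xi+(1-\kappa M)\sigma_M,\\
B&=U_0-\xi U_1-\big(1-7M+(7k-3)\xi\big)\sigma-(N+J\xi)\sigma_\xi-(2M+\xi-\kappa M\xi)\sigma_M .
\end{align*}
The stated formulas for $A$ and $B$ follow from \eqref{sigma} and the expansions
\begin{align*}
U_1={}&1-4M+(4-5k)\xi+(1-6k)M^2+(11k-4)M\xi+(5k^2-7k+2)\xi^2,\\
U_0-\xi U_1={}&-2\xi+(9k-2)\xi^2-20M\xi+36M^2-(4k^2-6k+2)\xi^3\\
&+(2-k)M\xi^2+(6-30k)M^2\xi+12M^3 .
\end{align*}
Since $D_1\ln(\rho^{\gamma-2}/r)=1-M-(4k-3)\eta$, equation \eqref{Peq} gives \eqref{Geq}.

Next,
\[
D_2\Theta=(1-M)^2(P+\sigma)+(1+M)^2D_2\eta+\big(2(1+M)\eta-2(1-M)\xi-12M^2\big)D_2M .
\]
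Using \eqref{etaeq} and \eqref{eta0}, we get \eqref{Theq} with $\mu=\tau\xi+4M-2k\underline\eta+2D_2M/(1+M)$ and
\begin{align*}
Q={}&(1-M)^2\sigma+(1+M)^2\big((1+M)\xi-6M^2+(\tau\xi+4M)\underline\eta-k\underline\eta^2\big)\\
&-\frac{4(1-M)\xi+4M^2(3+M)}{1+M}\big((1+\kappa M)\xi-2M\big).
\end{align*}
Collecting the powers of $\xi$ gives $Q_2$, $Q_1$ and $Q_0$.

For \eqref{Weq}, use $1-2\delta=2\kappa\delta$ and $\tau=2\kappa-k$ to write
\[
D_1W=2(\delta-M)\big(2M-(1-\kappa M)\eta\big)+J\eta-N=2\kappa\eta W+E .
\]
Finally, $D_2(\xi-M)-P=\sigma-(1+\kappa M)\xi+2M$. The linear part of this polynomial is $-2(\xi-M)$, and its value at $\xi=M$ is the last term of \eqref{beq}.
\end{proof}

The last term of \eqref{beq} is nonnegative for every $M$, because $16(1-k)^2<8k(8k-2)$.

\section{Invariant domains}\label{S4}

We first determine the signs of the source terms. Corresponding to the two cases of Assumption \ref{asu2}, we use two sets in the $(M,\xi,\eta)$-space:
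\begin{align*}
\mathcal D_a&=\{0\le M\le\xi\le\bar\xi(M),\ M\le\tfrac34\delta,\ \Theta\ge0\},\\
\mathcal D_b&=\{0\le M\le\xi\le\ve_0,\ \Theta\ge0\}.
\end{align*}
The constant $\ve_0$ is chosen in Lemma \ref{lemb}. By \eqref{div}, $\xi+\eta\ge0$ on both sets.

\begin{lemma}\label{lema}
Let $\frac75\le\gamma\le3$. On $\mathcal D_a$ we have
\[
A\ge0,\qquad B\ge0,\qquad Q\ge0,\qquad E\ge\frac M{144}+\frac{\xi\Theta}4 .
\]
Moreover $(1+\kappa M)\xi-2M<0$ at the points of $\mathcal D_a$ with $M=\frac34\delta$.
\end{lemma}

\begin{proof}
We have $\frac35\le k\le1$, $\ \frac14\le\delta\le\frac5{12}$, $\ kM\le\frac3{16}$, $\ M\le\frac5{16}$ and
\[
M\le\xi\le\xi_1:=\frac{1+2M}{4k}.
\]

\emph{Sign of $A$.} Since $2\tau\le5k-3$, $\ 5k-3\ge0$ and $M\le\xi$, we get $A\ge\xi(A_2\xi+\tilde A_1)$, where
\[
\tilde A_1=A_1-(5k-3)M-6M^2(1-M)=2k+(15k-13)M-(1-k)(8M^2+14M^3).
\]
It suffices to show $A_2\xi+\tilde A_1\ge0$ at $\xi=M$ and at $\xi=\xi_1$, for $k\in[\frac35,1]$ and $M\in[0,\frac5{16}]$. At $\xi=M$ this expression is concave in $k$. Its values for $k=\frac35$ and $k=1$ are
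\[
\tfrac1{25}(30-172M+376M^2-272M^3)\ge\tfrac1{25}(30-172M+291M^2)>0
\]
and $2-4M+12M^2(2-3M)>0$. At $\xi=\xi_1$ we use $4k^2-1\le k(5k-2)$ to bound it from below by
\[
\tilde A_1+(1+2M)\Big(-\tfrac34(1+k)+2(5-2k)M-3(5k-2)M^2\Big).
\]
This is affine in $k$. Its values for $k=\frac35$ and $k=1$ are $\frac15(6M+45M^2-58M^3)$ and $\frac12+5M+3M^2-18M^3$, and both are nonnegative.

\emph{Sign of $B$.} From $8k+4\ge12k$ and $M\le\xi$ we get $B\ge M\xi\,g(\xi)$, where
\[
g(\xi)=-12k\big(3-k-(5k-3)M\big)\xi^2+B_2\xi+48kM^2(1+2M)-12M^3 .
\]
The function $g$ is concave and $g(0)\ge0$, so we only need $g(\xi_1)\ge0$. Since $48kM\le9\le20k-2$,
\begin{align*}
\frac{g(\xi_1)}{\xi_1}&=15-5k-(31k+41)M+(192k^2+20k-2)M^2-\frac{48kM^3}{1+2M}\\
&\ge15-5k-(31k+41)M+192k^2M^2 .
\end{align*}
The last expression decreases in $M$ on $[0,\frac3{16k}]$. At $M=\frac3{16k}$ it equals $(255k-80k^2-123)/(16k)$. The numerator is concave, with values $\frac65$ at $k=\frac35$ and $52$ at $k=1$.

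\emph{Sign of $Q$.} Clearly $Q_0\ge0$. Also $Q_1\ge\frac32-4M^2-6M^4>0$, and $Q_2>0$ because $M^2+3kM<1$.

\emph{Lower bound on $E$.} By \eqref{div} and $k(1+M)^{-2}\ge\frac14$, we have $E\ge\frac14\xi\Theta+M\varphi(\xi)$, where
\[
\varphi(\xi)=\frac{4\xi(k\xi+2\delta M)}{(1+M)^2}+4(\bar\xi-\xi)-2\delta\xi+(2-8\delta)M+4M^2 .
\]
For $\xi\le\bar\xi$ we have $8k\xi\le2(1+M)^2$ and $8\delta M\le2\delta(1+M)^2$. Hence $\varphi'<0$ there, and $\varphi(\xi)\ge\varphi(\bar\xi)$. Now $\bar\xi\ge\delta(1+M)$, and
\[
4(k\bar\xi+2\delta M)=(1+M)^2+M\big(8\delta-(4k+1)M\big)\ge(1+M)^2+\tfrac45M(1+M),
\]
because $8\delta-4kM-\frac95M\ge\frac{133}{20}\delta-\frac34\ge\frac45$. Therefore
\[
\varphi(\bar\xi)\ge\delta(1-2\delta)+\Big(2-\frac{36}5\delta\Big)M+4M^2
\ge\frac5{72}-M+4M^2\ge\frac1{144}.
\]

Finally, at $M=\frac34\delta$,
\[
(1+\kappa M)\bar\xi-2M=\delta\Big(\big(\tfrac{11}8-\tfrac34\delta\big)\big(1+\tfrac{15}{16}\delta\big)-\tfrac32\Big)
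=-\frac\delta{128}(16-69\delta+90\delta^2)<0 .\qedhere
\]
\end{proof}

\begin{remark}
At $M=0$ we have $A=k\xi\big(2-3(1+k)\xi\big)$. This is nonnegative on $[0,\delta]$ exactly when $\gamma\ge\frac75$, which is the origin of our restriction on $\gamma$. We do not know whether \eqref{super} alone is sufficient when $1<\gamma<\frac75$.
\end{remark}

For small $\xi$ we use the function
\[
L=\xi-M+\frac{7k-4}4\,\xi^2+(1-k)M^2 .
\]

\begin{lemma}\label{lemb}
There is an absolute constant $\ve_0\in(0,\frac1{10}]$ such that, for $1<\gamma\le3$, on $\mathcal D_b$ we have $A,B,Q\ge0$, $\ \sigma\le0$ and
\begin{equation}\label{Leq}
\tfrac38\xi^2\le L\le2\xi,\qquad D_1L\le-M-\tfrac18\xi^2 .
\end{equation}
\end{lemma}

\begin{proof}
For $0\le M\le\xi$, uniformly in $k$,
\[
A=2k\xi+O(\xi^2),\quad B=M\xi^2\big(24-8k+O(\xi)\big),\quad Q=M^3\xi\big(10-4k+O(\xi)\big),
\]
and $\sigma=-\xi+O(\xi^2)$. The bounds on $L$ follow from
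\[
L=(\xi-M)\big(1-(1-k)(\xi+M)\big)+\tfrac{3k}4\xi^2 .
\]
By \eqref{Meq} and \eqref{xieq},
\[
D_1L=-\big(\tfrac k2\xi+O(\xi^2)\big)\eta-2M-k\xi^2+O(M\xi+\xi^3),
\]
where the $O$-terms do not depend on $\eta$. The coefficient of $\eta$ is nonpositive for small $\xi$. So we may replace $\eta$ by its lower bound $-\xi$, which gives the result.
\end{proof}

We fix $\ve_*=\ve_0^2/16$. In the rest of this section the data satisfy Assumptions \ref{asu1} and \ref{asu2}, and $\mathcal D$ is the corresponding set $\mathcal D_a$ or $\mathcal D_b$. We consider a smooth solution with $|u|+h\le\Lambda$ on a closed truncated cone
\[
\Omega=\{0\le t\le t_1,\ 0\le r\le\ell-\Lambda t\},\qquad t_1\le\ell/(2\Lambda).
\]
Backward characteristics cannot leave $\Omega$ through its right boundary.

\begin{theorem}\label{inv}
On $\Omega$ we have $(M,\xi,\eta)\in\mathcal D$, $\ P\ge0$ and $M<\frac34\delta$.
\end{theorem}

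\begin{proof}
\emph{Step 1.} Suppose first that on $\Omega$
\begin{equation}\label{prov}
-\tfrac12\le M\le\tfrac34\delta\quad\hbox{in case (a)},\qquad |M|,|\xi|\le\ve_0\quad\hbox{in case (b)}.
\end{equation}
Then $c_1<0<c_2$. Backward 1-characteristics reach $t=0$, and backward 2-characteristics reach $t=0$ or $r=0$. In this step, constants may depend on the solution. Recall that $M,\xi,\eta,\Theta,P$ are $O(r)$. With $F^-=\max(-F,0)$, define the bounded nondecreasing functions
\[
e(t)=\sup_{\Omega\cap\{t'\le t\}}\frac{P^-+\Theta^-+(\xi-M)^-+M^-+W^-}r,\qquad I(t)=\int_0^te(t')\,dt' .
\]
In case (b), $W$ and $E$ are omitted here and below.

Let $M^*=\max(M,0)$. Let $\xi^*$ be the point nearest to $\xi$ in $[M^*,\bar\xi(M^*)]$, or in $[M^*,\ve_0]$ in case (b). Let $\eta^*=\max(\eta,\underline\eta(M^*,\xi^*))$. The point $(M^*,\xi^*,\eta^*)$ belongs to $\mathcal D$ and is within $Cre$ of $(M,\xi,\eta)$. Both points have norm $O(r)$, and the gradients of $A(\xi+\eta)+B$ and $Q$ vanish at the origin. So Lemmas \ref{lema} and \ref{lemb} give
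\[
A(\xi+\eta)+B\ge-Cr^2e,\qquad Q\ge-Cr^2e,\qquad E\ge-Cre .
\]

By \eqref{Geq}, $\partial_1G\ge-Ce$ wherever $G<0$. Hence $P^-\le CrI$. In the same way \eqref{Weq} gives $W^-\le CI$. Since $W>0$ near $r=0$, this implies $W^-\le CrI$.

Now let $F$ be a $C^1$ function which is nonnegative on $t=0$ and on $r=0$, and which satisfies
\[
D_2F\ge-CrI-Cr^2e\qquad\hbox{wherever }F<0 .
\]
Along the backward 2-characteristic from $(r,t)$, the radius and $I$ do not increase, and the elapsed time is at most $Cr$. Integration therefore gives $F^-\le CrI$. This applies to $F=\Theta$ by \eqref{Theq}, and to $F=\xi-M$ by \eqref{beq}. It then applies to $F=M$, because $D_2M=(\xi-M)+(\kappa\xi-1)M$. Here the terms $-2(\xi-M)$ and $-M$, which are not small, are positive where the corresponding $F$ is negative.

We have shown $e\le CI$. By Gronwall's inequality $e=0$, so $(M,\xi,\eta)\in\mathcal D$ and $P\ge0$.

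\emph{Step 2.} The inequalities \eqref{prov} are strict at $t=0$. Suppose that equality first occurs at some time $t_2\le t_1$. Step 1 applies up to that time. In case (a) we must have $M=\frac34\delta$ at some point with $r>0$, and $D_2M\ge0$ there. This contradicts Lemma \ref{lema}. In case (b), $L$ does not increase along 1-characteristics. So $M^2\le\xi^2\le\frac{16}3\ve_*<\ve_0^2$, again a contradiction.
\end{proof}

Next we derive estimates which do not depend on $\Omega$. For $(r,t)\in\Omega$, let $(r_0,0)$ be the starting point of the 1-characteristic through $(r,t)$. We call $r_0$ the \emph{foot} of $(r,t)$. On this curve we use the parameter $s$ with $D_1=d/ds$, so that $ds=-dr/((1-M)r)$.

\begin{lemma}\label{bounds}
The following hold on $\Omega$.
\begin{itemize}
\item[{\rm(i)}] $\frac1{48}h_0(r_0)\le h\le2h_0(r_0)$, and $\frac1{96}h_0(r_0)t\le r_0-r\le2h_0(r_0)t$.
\item[{\rm(ii)}] $\int(M+\xi^2)\,ds\le C$ on each 1-characteristic, with an absolute constant $C$.
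\item[{\rm(iii)}] $-1\le-\xi\le\eta\le\max\{5,\max_{[0,r_0]}\eta(\cdot,0)\}$.
\item[{\rm(iv)}] Let $0<\ve\le\ve_0$. If $\xi\le\ve^2/9$ at a point of a 1-characteristic, then $\xi\le\ve$ at all its later points. There is $\theta_\ve>0$, depending only on $\ve$, such that $\xi\le\ve$ whenever $r\le\theta_\ve r_0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $Z=h-\kappa u$, a multiple of a Riemann variable. Then
\begin{equation}\label{Zeq}
\tfrac12h\le Z\le h,\qquad D_1Z=-2\kappa Mh\le0,
\end{equation}
so $h\le2h_0(r_0)$.

In case (a), \eqref{Weq} and Lemma \ref{lema} show that $h^2W+Z^2/576$ is nondecreasing in $s$. Since $0\le W\le\delta$, this quantity is at most $h^2$, and initially it is at least $h_0^2(r_0)/48^2$. This gives the lower bound on $h$. Integrating \eqref{Weq}, we then get $\int(M+\xi\Theta)\,ds\le C$. By \eqref{Meq}, \eqref{xieq} and \eqref{div},
\[
D_1(M\xi)=\xi^2+O(M+\xi\Theta),
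\]
which proves (ii). In case (b), \eqref{Leq} gives (ii) and $\int M\,ds\le2\ve_*$. The lower bound on $h$ then follows from $D_1\ln Z\ge-4M$. In both cases, integrating $dr/dt=u-h$ completes (i).

By \eqref{etaeq}, $D_2\eta\le1+2\eta-\frac12\eta^2<0$ where $\eta\ge5$. Since $\eta=0$ at $r=0$, (iii) follows.

While $\xi\le\ve$, the function $L$ does not increase. Starting from a point with $\xi\le\ve^2/9$ we thus have $\xi^2\le\frac{16}{27}\ve^2$, and $\xi$ cannot reach $\ve$. If no such point lies between $(r_0,0)$ and $(r,t)$, then (ii) gives $(\ve^2/9)^2\ln(r_0/r)\le C$. This proves (iv).
\end{proof}

\section{Global existence on the entire half line $r\in[0,\infty)$}\label{S5}

\subsection{Subsonic expanding waves}

Lemma \ref{bounds} and \eqref{space} bound the gradient of the solution by $C/r$. To exclude a singularity at the center we must gain a factor $r$. This comes from an upper bound on $P$.

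\begin{lemma}\label{center}
In the setting of Section \ref{S4}, let $t_0>0$ and $0<a<b\le\ell$. Let $\Omega'$ be the set of points of $\Omega$ with $t\ge t_0$ and $r_0\le b$, and suppose that $r_0\ge a$ on $\Omega'$. Then
\[
\xi+|\eta|\le Cr\qquad\hbox{on }\Omega'\cap\{t\ge2t_0\}.
\]
The constant depends only on $K,\gamma,t_0,a,b$, on upper bounds for $\rho_0$, $1/\rho_0$ and $P(\cdot,0)$ on $[a,b]$, and on an upper bound for $\eta(\cdot,0)$ on $[0,b]$.
\end{lemma}

\begin{proof}
By Lemma \ref{bounds}, the quantities $\rho$, $1/\rho$, $|\eta|$ and $t$ are bounded by $C$ on all 1-characteristics with foot in $[a,b]$. Since $0\le M\le\xi\le1$, we have $A(\xi+\eta)+B\le C\xi(\xi+|\eta|)$. We integrate \eqref{Geq}, using $G\ge0$ and Lemma \ref{bounds}(ii). This gives on $\Omega'$
\begin{equation}\label{Pint}
\frac{P(r,t)}r\le C+C\int_r^{r_0}\frac{\xi(\xi+|\eta|)}{y^2}\,dy,
\end{equation}
where the integral is along the 1-characteristic and $y$ denotes the radius.

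Set $H=1+\max_{\Omega'}(t-t_0)P/r$, which is finite. Fix $0<\ve\le\ve_0$ and a point $(r,t)\in\Omega'$ with $d=t-t_0>0$. Below, $C$ does not depend on $\ve$. On $\Omega'$ the speeds $|c_i|$ are bounded from below, and $d\le C$. So there is $c_\ve>0$ with the following property. From any point of the 1-characteristic in \eqref{Pint} with $y\le c_\ve d$, the backward 2-characteristic reaches the center at a time not earlier than $t_0+d/2$, and its radius stays below $\theta_\ve a$. It stays in $\Omega'$, since the foot decreases along it.

On this 2-characteristic $\xi\le\ve$ by Lemma \ref{bounds}(iv), so $\sigma\le0$. Hence
\[
D_2\xi\le P\le\frac{2Hy}d,\qquad D_2\eta\le C\xi ,
\]
the second by \eqref{etaeq}. We have $D_2=(1+M)y\,d/dy$, and $\xi=\eta=0$ at the center. Together with $\eta\ge-\xi$, this gives
\begin{equation}\label{lin}
\xi+|\eta|\le CHy/d .
\end{equation}
So the integrand of \eqref{Pint} is at most $C\min(H^2/d^2,\ve/y^2)$ for $y\le c_\ve d$. For larger $y$ it is at most $C/y^2$. Multiplying \eqref{Pint} by $d$ and taking the maximum, we find
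\[
H\le C+C\sqrt\ve\,H+C/c_\ve .
\]
Fixing $\ve$ small gives $H\le C$. For $d\ge t_0$, the claim now follows from \eqref{lin} if $r\le c_\ve d$, and from Lemma \ref{bounds}(iii) otherwise.
\end{proof}

\begin{theorem}\label{ex1}
Under Assumptions \ref{asu1} and \ref{asu2}, the equations \eqref{Euler} have a unique smooth solution on $r\ge0$, $t\ge0$. It satisfies \eqref{signs}, $M<\frac34\delta$ and the estimates of Lemma \ref{bounds} for all time.
\end{theorem}

\begin{proof}
Let $\Lambda=4\sup h_0$ and fix $\ell>0$. In Cartesian coordinates the system is symmetrizable hyperbolic for $\rho>0$. We use its standard local theory \cite{Kato}, \cite[Theorems 2.1 and 2.2]{Majda}, in the following form. There is a unique smooth solution on $\Omega$ for small $t_1$. It can be continued as long as its $C^1$ norm and $1/\rho$ stay bounded and $\sup(|u|+h)<\Lambda$. (The last condition gives the lateral boundary term in the energy estimates a favorable sign.) By uniqueness the solution is spherically symmetric.

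By Theorem \ref{inv} and Lemma \ref{bounds}(i), $|u|+h\le3\sup h_0$, and $\rho$ has positive upper and lower bounds independent of $t_1$. Choose $t_0>0$ so that the local solution exists beyond the time $2t_0$. We apply Lemma \ref{center} with $b=\ell$ and $a=\frac{t_0}{96}\min_{[0,\ell]}h_0$. In view of \eqref{space} and $0\le M\le\xi$, it bounds $\rho_r$, $u_r$ and $u/r$ for $t\ge2t_0$, independently of $t_1$. Thus the solution exists up to $t_1=\ell/(2\Lambda)$. Letting $\ell\to\infty$ finishes the proof.
\end{proof}

\subsection{A gas initially at rest}

\begin{theorem}\label{ex2}
Let $1<\gamma\le3$, let $u_0=0$, and let $\rho_0>0$ be smooth and radial with $\Delta(\rho_0^{\gamma+1})\le0$. If $\gamma<\frac75$, assume also $r|\rho_0'|\le\ve_*\rho_0$. Then \eqref{Euler} has a unique smooth solution on $\R^3\times\R$. It satisfies
\begin{equation}\label{est}
|u|<\frac{3h}{4(\gamma+1)},\qquad r|\rho_r|\le3\rho,\qquad r|u_r|\le3h,
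\end{equation}
and
\begin{equation}\label{profile}
C^{-1}\rho_0(R)\le\rho(r,t)\le C\rho_0(R),\qquad\hbox{where }R=r+h_0(R)|t|
\end{equation}
and $C$ depends only on $\gamma$. Moreover $(\rho,u)\to(\bar\rho,0)$ as $r+|t|\to\infty$, where $\bar\rho=\lim_{r\to\infty}\rho_0(r)\ge0$.
\end{theorem}

\begin{proof}
Let $f=\rho_0^{\gamma+1}$. Since $(r^2f')'\le0$, we have $f'\le0$. The function $rf$ is concave and positive on $(0,\infty)$, so $(rf)'\ge0$. By \eqref{rest}, these facts give $0\le\xi\le\delta$ at $t=0$. Also $M=\Theta=0$ and $P\ge0$ there. So Theorem \ref{ex1} gives the solution for $t\ge0$. We extend it by $(\rho,u)(r,-t)=(\rho,-u)(r,t)$. The extension is smooth across $t=0$ by local existence and uniqueness. From now on let $t\ge0$.

The bounds \eqref{est} follow from Theorem \ref{ex1}, \eqref{space} and Lemma \ref{bounds}(iii). Since $h_0$ is nonincreasing, $R$ is uniquely defined. By Lemma \ref{bounds}(i), if $r_0\ge R$ then $r_0\le r+2h_0(R)t\le2R$. If $r_0\le R$, then in the same way $r_0\ge R/96$. As $f$ is nonincreasing and $rf$ is nondecreasing, $\rho_0(r_0)$ and $\rho_0(R)$ are comparable. This proves \eqref{profile}.

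By Lemma \ref{bounds}(i), $r_0\to\infty$ as $r+t\to\infty$. If $\bar\rho=0$, then $|u|\le h\le2h_0(r_0)\to0$. Suppose $\bar\rho>0$. The monotone function $(rf)'$ has the same limit as $f$, so $\xi(r_0,0)\to0$. By Lemma \ref{bounds}(iv) and \eqref{Leq}, both $\sup M$ and $\int M\,ds$ on the 1-characteristic from $(r_0,0)$ tend to zero. Then \eqref{Zeq} gives $h/h_0(r_0)\to1$ and $u\to0$.
\end{proof}

\begin{remark}
If $\rho_0^\nu$ is superharmonic with $\nu\ge\gamma+1$, then so is $\rho_0^{\gamma+1}$, and $r|\rho_0'|\le\rho_0/\nu$. Taking $\nu=1/\ve_*$, we get solutions with arbitrarily large ratio $\rho_0(0)/\bar\rho$ for every $1<\gamma\le3$.
\end{remark}

\subsection{Implosions without shocks}

The constants above do not depend on $\max\rho_0$. So we can let the central density tend to infinity.

\begin{theorem}\label{ex3}
Let $\rho_0$ satisfy the hypotheses of Theorem \ref{ex2} on $r>0$ only, and let $\rho_0(r)\to\infty$ as $r\to0$. Then the Euler equations have a spherically symmetric weak solution on $\R^3\times\R$ which is locally Lipschitz away from $(x,t)=(0,0)$, equals $(\rho_0,0)$ at $t=0$, and satisfies \eqref{profile}. In particular $\rho\to\infty$ as $(x,t)\to(0,0)$.
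\end{theorem}

\begin{proof}
Let $\chi_n$ be smooth, concave and nondecreasing, equal to the identity on $[0,n]$ and constant on $[n+1,\infty)$. Define $\rho_{0,n}^{\gamma+1}=\chi_n(\rho_0^{\gamma+1})$. This function is smooth and superharmonic on $\R^3$. Since $y\chi_n'(y)\le\chi_n(y)$, the cutoff does not increase $r|\rho_0'|/\rho_0$. For each $a>0$ we have $\rho_{0,n}=\rho_0$ on $r\ge a$ when $n$ is large. Let $(\rho_n,u_n)$ be the solutions of Theorem \ref{ex2}.

For large $n$ and $t\ge0$, Lemma \ref{bounds}(i) gives
\[
\min\{1,\ r+h_0(1)t/96\}\le r_0\le\max\{1,\ r+2h_0(1)t\}.
\]
So $\rho_n$, $1/\rho_n$ and $u_n$ are bounded uniformly in $n$ on compact sets which avoid $(0,0)$. So are their Cartesian gradients, by \eqref{est} away from the center and by Lemma \ref{center} near it. The equations then bound the time derivatives. A subsequence converges locally uniformly to a locally Lipschitz solution on the complement of $(0,0)$, and \eqref{profile} passes to the limit.

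Near $r=0$ we have $\rho\le C\rho_0(r)\le Cr^{-\delta}$ and $|u|\le h$. Hence the densities and fluxes of mass and momentum are $O(1/r)$. Cutting off a test function in a spacetime ball of radius $\ve$ about $(0,0)$ produces an error $O(\ve^2)$. Thus the limit is a weak solution on $\R^3\times\R$.
\end{proof}

For $\frac75\le\gamma\le3$ one may take $\rho_0^{\gamma+1}=g(1/r)$, with any smooth, positive, concave function $g$ which tends to infinity. The blowup can therefore be arbitrarily slow. For instance, if $g(y)=\ln(e+y)$, then $\rho(0,t)$ is comparable to $\big|\ln|t|\big|^{1/(\gamma+1)}$ as $t\to0$.

\section{Singularity formation}\label{S6}

We finally show that the exponent in \eqref{super} cannot be lowered. Fix a smooth, positive, radial, superharmonic function $\psi$ on $\R^3$ with $\psi=1/r$ for $r\ge1$.

\begin{theorem}\label{sing}
Let $1<\gamma\le3$ and $0<\nu<\gamma+1$. Take $u_0=0$ and $\rho_0=(1+\ve\psi)^{1/\nu}$, so that $\rho_0^\nu$ is superharmonic. If $\ve>0$ is small enough, then \eqref{Euler} has no smooth solution for all $t\ge0$.
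\end{theorem}

\begin{proof}
By \eqref{rest}, at $t=0$ and for $r\ge1$,
\begin{equation}\label{P0}
M=\Theta=0,\qquad \xi=-\eta=\frac\ve{\nu(r+\ve)},\qquad P=-2(\gamma+1-\nu)\xi^2<0 .
\end{equation}
Suppose that a global smooth solution exists. Let $\Gamma$ be the 2-characteristic from $(1,0)$, and let $\Pi$ be the closed region to its right. Constants below depend only on $K$, $\gamma$ and $\nu$.

\emph{Step 1.} We claim that on $\Pi$
\begin{equation}\label{boot}
|\ln\rho|+r^{1/2}(|M|+|\xi|)\le5\ve/\nu .
\end{equation}
We argue by continuity in time on each characteristic triangle with base $[1,b]$. The bound is strict at $t=0$. Assume that it holds up to some time. Then $c_2$ and $-c_1$ equal $\sqrt{K\gamma}\,(1+O(\ve))$. So the foot of a point satisfies $1\le r\le r_0\le3r$, and $\int ds\le C$ on each 1-characteristic.

By \eqref{etaeq}, $D_2\eta\le C\ve r^{-1/2}(1+\eta)$ where $\eta\ge0$. Since $D_2=(1+M)r\,d/dr$, we get $\eta\le C\ve$. On a 1-characteristic, $\int\eta\,ds$ is the decrease of $\ln\rho$, which is $O(\ve)$. These two facts give $\int|\eta|\,ds\le C\ve$.

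We have $|A|\le C\ve r^{-1/2}$ and $|B|\le C\ve^3r^{-3/2}$. Integrating \eqref{Geq} gives
\begin{equation}\label{Prep}
\frac{P(r,t)}r=(1+O(\ve))\frac{P(r_0,0)}{r_0}+O(\ve r^{-3/2})\Big(\ve^2+\int|\xi+\eta|\,ds\Big).
\end{equation}
In particular $|P|\le C\ve^2r^{-1/2}$. Let a prime denote $d/dr$ along a 2-characteristic. From $D_2\xi=P+\sigma$, \eqref{Meq} and $D_2\ln\rho=-\xi$, we find
\[
(r\xi)'=O(\ve^2r^{-1/2}),\qquad (r^2M)'=r\xi+O(\ve^2),\qquad (\ln\rho)'=-\xi/r+O(\ve^2r^{-2}).
\]
Integrating from $t=0$, we get
\[
|\xi|,\ |M|\le\frac\ve{\nu r}+C\ve^2r^{-1/2},\qquad |\ln\rho|\le\frac{2\ve}\nu+C\ve^2 .
\]
For small $\ve$ this improves \eqref{boot}, and the claim follows.

\emph{Step 2.} Every 2-characteristic in $\Pi$ now extends to $r=\infty$, and on it $|\mu|\le C\ve r^{-1/2}$ and $|Q|\le C\ve^4r^{-2}$. We remove $\mu$ from \eqref{Theq} by an integrating factor of size $1+O(\ve)$. The resulting function $Y=(1+O(\ve))\Theta$ vanishes at $t=0$ and satisfies
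\[
Y'=-q(r)Y^2+F,\qquad q\ge\frac1{4r},\qquad F=(1+O(\ve))\frac Pr+O(\ve^4r^{-3}).
\]
In particular $\int|F|\,dr\le C\ve^2$. The function $\tilde Y=Y+\int_r^\infty F$ is nonincreasing. If it were negative somewhere, then for large $r$ we would have $|Y|\ge|\tilde Y|/2$ and $\tilde Y'\le-\tilde Y^2/(16r)$. This forces blowup at a finite radius. Hence
\begin{equation}\label{nec}
Y(r)+\int_r^\infty F\ge0\qquad\hbox{on every 2-characteristic in }\Pi .
\end{equation}
Together with $Y'\le F$, this gives $|\Theta|\le C\ve^2$ on $\Pi$.

\emph{Step 3.} By \eqref{div} and \eqref{boot}, we now have $|\xi+\eta|\le C\ve^2$ on $\Pi$. We return to \eqref{Prep}, and use \eqref{P0} and $r_0\le3r$. For some $c>0$ independent of $\ve$, we obtain
\[
F\le-c\,\ve^2r^{-3}+C\ve^3r^{-3/2}.
\]
So $\int_1^\infty F\,dr<0$ on $\Gamma$ when $\ve$ is small. Since $Y(1)=0$, this contradicts \eqref{nec}.
\end{proof}

Combining Theorems \ref{ex2} and \ref{sing}, we reach the following conclusion for $\frac75\le\gamma\le3$ and $\nu>0$. All smooth radial data at rest with $\rho_0^\nu$ superharmonic have global smooth solutions if and only if $\nu\ge\gamma+1$. In particular, a superharmonic density or a superharmonic pressure is not enough.

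\end{document}
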